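\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cart}{\mathbin{\square}}

\title{Hardness of 4-Cycle Detection and Girth Approximation from Hypercliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reduce the detection of a $4$-clique in a $3$-uniform hypergraph on $N$ vertices to the detection of a $4$-cycle in undirected bipartite graphs. The graphs can be chosen to have $n=O(N^{16/7})$ vertices, or to have $m=O(N^{10/3})$ edges. Under the hyperclique hypothesis, it follows that detecting a $4$-cycle, and approximating the girth with stretch below $3/2$, require $n^{7/4-o(1)}$ time and $m^{6/5-o(1)}$ time. It also follows that the simple $O(n\Delta^2)$-time algorithm is optimal, up to a factor $n^{o(1)}$, for maximum degree $\Delta\le n^{1/4}$. The bounds apply to all algorithms, including those that use fast matrix multiplication, and a superlinear bound remains as long as the exponent of the hyperclique problem exceeds $10/3$. Earlier superlinear bounds assumed that triangle detection is itself superlinear, or used hypotheses that Alman and Vassilevska Williams have recently refuted.

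The main idea is that the Cartesian product of two graphs without $4$-cycles has no $4$-cycles other than its squares, and that the four sides of a square can test the four triples of a hyperclique. Using Sidon sets and Behrend sets, we place many such products on one vertex set without creating new $4$-cycles. We also prove that the exponent $6/5$ is the best possible for reductions in which each edge tests one triple.
\end{abstract}

\section{Introduction}
Consider an undirected graph $G$ on $n$ vertices and $m$ edges, possibly with positive edge lengths. The length $g$ of its shortest cycle is called its \emph{girth}, and an algorithm that finds a cycle of length at most $cg$ has \emph{stretch}~$c$.

Itai and Rodeh~\cite{IR} obtained stretch $4/3$ for unweighted graphs in $O(n^2)$ time, and Roditty and Vassilevska Williams~\cite{RV} obtained stretch $2$ in $\Ot(n^{5/3})$ time.\footnote{The notation $\Ot$ suppresses polylogarithmic factors.} These are the first two points of a general trade-off: for each integer $k\ge2$, stretch $2k/3$ takes $\Ot(m+n^{1+2/k})$ time, even with real lengths~\cite{KRSVZ,KRV}. Kadria~\cite{Kadria} recently made the whole trade-off deterministic. Stretch $5/3$ is now possible in slightly subquadratic time in unweighted graphs~\cite{Beyond}, but the quadratic exponent for stretch $4/3$ has not been improved since 1978.

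One obstacle is \emph{$4$-cycle detection}. A bipartite graph has girth either $4$ or at least $6$, so any algorithm with stretch below $3/2$ decides whether it has a $4$-cycle. Up to subpolynomial factors, the best bounds for this problem are $O(n^2)$ and $O(m^{4/3})$~\cite{YZ,AYZ}, and Yuster and Zwick~\cite{YZ} conjectured that the exponent $2$ is optimal.

There is little evidence even for a superlinear lower bound. Abboud, Bringmann, Khoury, and Zamir~\cite{ABKZ} proved a bound of $m^{1.1194-o(1)}$, assuming that triangle detection needs $n^{2-o(1)}$ time in graphs of degree $\sqrt n$. Jin and Xu~\cite{JX} and Chan and Xu~\cite{CX} derived superlinear bounds for triangles from strong forms of the 3SUM and Exact Triangle hypotheses. Kadria, Roditty, and Vassilevska Williams~\cite{KRV} used a still stronger form of 3SUM to show that finding a cycle of length at most $4$ needs $n^{3/2-o(1)}$ time in graphs of degree $n^{1/4}$. All of these 3SUM and Exact Triangle hypotheses were refuted by Alman and Vassilevska Williams~\cite{AV}. This raises the question of whether the hardness of $4$-cycles can be derived from a problem that does not pass through triangles at all.

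\paragraph{Our results.}
We derive it from the \emph{hyperclique problem}: given a $3$-uniform hypergraph on $O(N)$ vertices, decide whether some four vertices span all four of their triples. Let $\eta\le4$ be the infimum of the exponents of randomized algorithms for this problem. The hyperclique hypothesis of Lincoln, Vassilevska Williams, and Williams~\cite{LVW} asserts that $\eta=4$, and it holds if Max-3-SAT on $\nu$ variables needs $2^{\nu-o(\nu)}$ time. After~\cite{AV} it seems unwise to depend on an exact exponent, so we state our results as reductions that remain meaningful when $\eta<4$.

\begin{theorem}\label{thm:main}
Fix $\delta\in(0,1/2]$ and let $\kappa=1+\delta+\min\{\delta,1/4\}$. There is a randomized reduction from the hyperclique problem to $n^{o(1)}$ instances of $4$-cycle detection in bipartite graphs with
\[
 n=\Theta(N^{4/\kappa})
\]
vertices and maximum degree at most $n^{\delta}$. The reduction takes $n^{1+\delta+o(1)}$ time.
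\end{theorem}

The choice $\delta=1/2$ gives $O(N^{16/7})$ vertices and $O(n^{3/2})$ edges, and the choice $\delta=1/4$ gives $O(N^{10/3})$ edges. Hence we obtain the following.

\begin{corollary}\label{cor:main}
Consider any algorithm that detects $4$-cycles, or that approximates the girth of unweighted graphs with stretch below $3/2$.
\begin{enumerate}
\item If it runs in $\Ot(m+n^\beta)$ time with $\beta\ge3/2$, then $\eta\le16\beta/7$.
\item If it runs in $\Ot(m^\beta)$ time with $\beta\ge1$, then $\eta\le10\beta/3$.
\end{enumerate}
Under the hyperclique hypothesis, it needs $n^{7/4-o(1)}$ time and $m^{6/5-o(1)}$ time. It also needs $n^{1+2\delta-o(1)}$ time on graphs of maximum degree $n^\delta$, for every $\delta\in(0,1/4]$.
\end{corollary}

The last bound is tight, because enumerating all paths with two edges takes $O(n^{1+2\delta})$ time. The first bound shows that stretch below $3/2$ is polynomially harder than stretch $2$ whenever $\eta>80/21\approx3.81$. The second shows that an almost-linear $4$-cycle algorithm would solve Max-3-SAT in $2^{5\nu/6+o(\nu)}$ time.

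For smaller stretch, a variant of the construction gives larger exponents.

\begin{theorem}\label{thm:small}
Let $0<\eps\le1$ and $\beta\ge1$.
\begin{enumerate}
\item If some stretch below $4/3$ can be achieved in $\Ot(m+n^{2-\eps})$ time for lengths in $\{1,2\}$, then $\eta\le4-\eps/3$.
\item If some stretch below $6/5$ can be achieved in $\Ot(m^\beta)$ time for unweighted graphs, then $\eta\le(8\beta+2)/3$.
\end{enumerate}
\end{theorem}

Table~\ref{tab:results} summarizes the bounds. They stop short of the Yuster--Zwick conjecture, and they do not decide whether the $2k/3$ trade-off is optimal. Our last theorem explains part of the gap. Call a graph, each of whose edges carries a triple of hypergraph vertices, \emph{sound} if each of its $4$-cycles carries the four triples of some quadruple. Theorem~\ref{thm:main} is proved with sound graphs, by deleting the edges whose triples are not hyperedges.

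\begin{theorem}\label{thm:limit}
The $4$-cycles of a sound graph with $n$ vertices and $m$ edges carry $O(m^{6/5})$ distinct quadruples, and hence $O(n^{9/5})$ distinct quadruples.
\end{theorem}

Thus, for reductions of this form, the exponent $6/5$ is optimal and the exponent $7/4$ cannot be raised beyond $9/5$.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}lllll@{}}
\hline
Reference & Stretch & Time & Lengths & Assumption\\
\hline
\cite{KRSVZ,Kadria} & $4/3$ & $\Ot(n^2)$ & real & (algorithm)\\
\cite{Beyond} & $5/3$ & $O(n^{1.9999})$ & unit & (algorithm)\\
\cite{KRV,Kadria} & $2$ & $\Ot(m+n^{5/3})$ & real & (algorithm)\\
\hline
\cite{ABKZ} & $<5/3$ & $\ge m^{1.1194-o(1)}$ & unit & triangle detection\\
\cite{KRV} & $<5/3$ & $\ge n^{3/2-o(1)}$, $m^{6/5-o(1)}$ & unit & Stronger 3SUM (refuted)\\
Corollary~\ref{cor:main} & $<3/2$ & $\ge n^{7/4-o(1)}$, $m^{6/5-o(1)}$ & unit & hyperclique\\
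Theorem~\ref{thm:small} & $<4/3$ & not $\Ot(m+n^{2-\eps})$ & $\{1,2\}$ & hyperclique\\
Theorem~\ref{thm:small} & $<6/5$ & $\ge m^{5/4-o(1)}$ & unit & hyperclique\\
\hline
\end{tabular}
\caption{Upper and lower bounds for girth approximation with small stretch in undirected graphs.}
\label{tab:results}
\end{table}

\paragraph{Techniques.}
Hypercliques reduce to \emph{directed} $4$-cycles, with a bound of $m^{4/3-o(1)}$~\cite{LVW}. If the directions are dropped, that graph is full of $4$-cycles that mean nothing. For longer cycles one can avoid them by subdividing edges, as in~\cite{LV}, but a $4$-cycle leaves no room for this. We use three ingredients instead.
\begin{enumerate}
\item \emph{Random labels} (Lemma~\ref{lem:label}). After the vertices of two bipartite graphs are labelled by hypergraph vertices, each edge of their product sees a triple and each square sees a quadruple.
\item \emph{Products of high girth} (Lemma~\ref{lem:product}). If the two factors have no $4$-cycles, then the squares are the only $4$-cycles of the product.
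\item \emph{Dense packing} (Lemma~\ref{lem:dense}). Large subgraphs of $\Theta(n^{1/4})$ products fit on the same $n$ vertices, in such a way that no $4$-cycle uses two of them.
\end{enumerate}

\paragraph{Related constructions.}
The parabola is a classical Sidon set, going back to Erd\H{o}s and Tur\'an~\cite{ET}, and Sidon sets are used to control $4$-cycles in~\cite{JX,KRV}. Confining short cycles to one piece of a graph by means of a Behrend set is the idea of Ruzsa and Szemer\'edi~\cite{RS}. Our labelled factors resemble the splittings of complete graphs without $4$-cycles studied by Axenovich and Martin~\cite{AM}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects definitions and known tools, and Section~\ref{sec:overview} outlines the construction. Section~\ref{sec:reductions} proves Theorems~\ref{thm:main}, \ref{thm:small}, and~\ref{thm:limit}, in this order.

\section{Preliminaries}\label{sec:prelim}
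All graphs are simple and undirected. Algorithms run on a word RAM with words of logarithmic size and may err with constant probability. When an algorithm is called polynomially many times, we repeat each call a logarithmic number of times to make its error negligible.

\paragraph{Hypercliques.}
We use the partite form of the problem, to which the general form reduces by taking four copies of the vertex set. The input consists of disjoint \emph{parts} $A,B,C,D$ of size $N$ and a set $T$ of triples, stored in a table of size $O(N^3)$. Throughout the paper, a \emph{triple} has its elements in three different parts and a \emph{quadruple} has one element in each part. A \emph{hyperclique} is a quadruple whose four triples all belong to $T$. By padding, we assume that $N$ is a sufficiently large power of two.

For completeness, we recall the link with Max-3-SAT~\cite{LVW}. Split the $\nu$ variables into four equal groups, and let each part be the set of assignments to one group. Give each clause to three groups that contain its variables. For each of the four sets of three groups, guess the number of its clauses that are satisfied, and put a triple in $T$ if it attains that number. There are polynomially many guesses, so Max-3-SAT can be solved in $2^{\eta\nu/4+o(\nu)}$ time.

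\paragraph{Cartesian products.}
The product $P\cart Q$ has vertex set $V(P)\times V(Q)$. It has a \emph{horizontal} edge $e\times\{y\}$ for every $e\in E(P)$ and $y\in V(Q)$, and a \emph{vertical} edge $\{x\}\times f$ for every $x\in V(P)$ and $f\in E(Q)$. For $e\in E(P)$ and $f\in E(Q)$, the $4$-cycle on the vertices of $e\times f$ is called a \emph{square}. If $P$ and $Q$ are bipartite, then so is $P\cart Q$.

\paragraph{Extremal constructions.}
For an element $z$ of a field of odd characteristic, write $\gamma(z)=(z,z^2)$. The sum and the sum of squares of two elements determine their product, and hence determine the two elements. Therefore
\begin{equation}\label{eq:sidon}
 \gamma(z_1)+\gamma(z_2)=\gamma(z_3)+\gamma(z_4)
 \quad\Longrightarrow\quad \{z_1,z_2\}=\{z_3,z_4\}\text{ as multisets}.
\end{equation}
For an odd prime $p$, let $\Pi_p$ be the bipartite graph on $\F_p^2\times\{0,1\}$ in which $(x,0)$ is adjacent to $(x+\gamma(u),1)$ for every $u\in\F_p$. It is $p$-regular, has $p^3$ edges, and has no $4$-cycle by~\eqref{eq:sidon}. We also need two classical results.

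\begin{lemma}[Behrend~\cite{Behrend}]\label{lem:behrend}
For every odd prime $p$, one can construct in $p^{1+o(1)}$ time a set $S\subseteq\F_p$ of size $p^{1-o(1)}$ such that $s+s'=2s''$ with $s,s',s''\in S$ implies $s=s'=s''$.
\end{lemma}

\begin{lemma}[Wenger~\cite{Wenger}]\label{lem:wenger}
For every prime $p$, one can construct in $O(p^4)$ time a $p$-regular bipartite graph with $p^3$ vertices on each side and girth at least $8$.
\end{lemma}

\section{Technical overview}\label{sec:overview}

\paragraph{One product.}
Let $P$ and $Q$ be copies of $\Pi_p$ with $p\approx N^{2/3}$. Label the two sides of $P$ with elements of $A$ and $C$, and the two sides of $Q$ with elements of $B$ and $D$. An edge of $P\cart Q$ consists of an edge of one factor and a vertex of the other, so it sees a triple. We keep it if this triple is in $T$. A square then survives exactly when its labels form a hyperclique, and there are no other $4$-cycles.

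The product has $\Theta(p^4)$ vertices, $\Theta(p^5)$ edges, and $p^6\approx N^4$ squares. With random labels, a given hyperclique appears on a square with constant probability. This yields the exponents $6/5$ in $m$ and $3/2$ in $n$.

\paragraph{The obstacle: the product is too sparse.}
Its degree is only about $n^{1/4}$, while a graph without $4$-cycles can have degree about $n^{1/2}$. We would like to put $p$ products on the same vertices, which would give $p^7\approx n^{7/4}$ squares. A random overlay fails, since it creates about $n^2$ new $4$-cycles.

\paragraph{Packing the products.}
We take the edges from a single parabola over the larger field $\F_{p^2}$. By~\eqref{eq:sidon}, all $4$-cycles of the resulting graph are parallelograms. Next, we color the edges with $p$ colors. The horizontal edges of one color come from a line in $\F_{p^2}$, and the vertical edges of that color come from a line in another direction. A linear change of coordinates then embeds each color class in $\Pi_p\cart\Pi_p$.

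It remains to destroy the parallelograms with two different colors $\lambda$ and $\lambda'$. Three of the four edges of a parallelogram can compute, each on its own, the values $\rho+2\lambda$, $\rho+2\lambda'$, and $\rho+\lambda+\lambda'$, for a common offset $\rho$. These values form an arithmetic progression. Requiring them to lie in a Behrend set forces $\lambda=\lambda'$, and loses only a factor $p^{o(1)}$ in the number of squares.

\section{The reductions}\label{sec:reductions}

\subsection{Labelling a template}

Let $P$ and $Q$ be bipartite graphs, each with a left and a right side. A \emph{$(P,Q)$-template} is an edge-colored graph $H$ together with, for each color $\lambda$, an embedding $\iota_\lambda$ of the subgraph formed by the edges of color $\lambda$ into $P\cart Q$. Here an embedding is an injective map on vertices that sends edges to edges. Different color classes may share vertices. A \emph{square of $H$} is a monochromatic $4$-cycle whose image is a square.

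\begin{lemma}[Random labels]\label{lem:label}
Suppose that each of $P$ and $Q$ has maximum degree at most $N$ and at most $N^2$ edges. Let $H$ be a $(P,Q)$-template with $t$ colors and $\sigma\ge1$ squares. Given a hyperclique instance, one can sample a spanning subgraph $G$ of $H$ in time
\[
 O\bigl(|V(H)|+|E(H)|+t(|V(P)|+|V(Q)|)\bigr)
\]
with the following properties.
\begin{enumerate}
\item If there is no hyperclique, then $G$ contains no square of $H$.
\item If there is a hyperclique, then $G$ contains a square of $H$ with probability at least $\frac1{17}\min\{1,\sigma/N^4\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each color, label the left vertices of $P$ with elements of $A$, the right vertices of $P$ with elements of $C$, the left vertices of $Q$ with elements of $B$, and the right vertices of $Q$ with elements of $D$. All labels are uniform and independent, also across colors.

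An edge of color $\lambda$ is mapped by $\iota_\lambda$ to $e\times\{y\}$ or to $\{x\}\times f$. In either case it specifies three vertices of $P$ and $Q$, and their labels for color $\lambda$ form a triple. We put the edge in $G$ if this triple is in $T$. The four edges of a square receive the four triples of one quadruple, so the square is in $G$ if and only if this quadruple is a hyperclique. This proves the first property.

Now fix a hyperclique $(a,b,c,d)$. Let $X$ be the number of squares of $H$ that receive this quadruple, and let $\mu=\mathbb{E}[X]=\sigma/N^4$. Condition on the event that one given square, with color $\lambda$ and image $e\times f$, receives it. The squares of other colors are independent of this event, and contribute at most $\mu$ to the conditional expectation of $X$.

For color $\lambda$, at most $2N$ edges of $P$ share exactly one endpoint with $e$, and at most $N^2$ share none. The conditional expected number of edges of $P$ labelled $(a,c)$ is therefore at most
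\[
 1+\frac{2N}{N}+\frac{N^2}{N^2}=4.
\]
The same holds for the edges of $Q$ labelled $(b,d)$, and the labels of $P$ and $Q$ remain independent. Distinct squares of color $\lambda$ have distinct images, so these squares contribute at most $16$. Summing over the given square, we get $\mathbb{E}[X^2]\le\mu(16+\mu)$. By the Cauchy--Schwarz inequality,
\[
 \Pr[X>0]\ge\frac{\mu^2}{\mathbb{E}[X^2]}\ge\frac{\mu}{16+\mu}\ge\frac{\min\{1,\mu\}}{17}.\qedhere
\]
\end{proof}

Consequently, the hyperclique problem can be solved by testing $O(\lceil N^4/\sigma\rceil)$ independent samples for a square. We now construct templates in which squares can be told apart from all other cycles by their length.

\subsection{Short cycles in a product}

\begin{lemma}[Cycles in a product]\label{lem:product}
Let $P$ and $Q$ be bipartite, and consider a cycle in $P\cart Q$ with $h$ horizontal edges and $v$ vertical edges. Then $h$ and $v$ are even. If $v=0$, then $h$ is at least the girth of $P$. If $h=0$, then $v$ is at least the girth of $Q$. If $h=v=2$, then the cycle is a square.
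\end{lemma}
\begin{proof}
The cycle projects to a closed walk of length $h$ in $P$ and a closed walk of length $v$ in $Q$. Both lengths are even, since the factors are bipartite. If $v=0$, the cycle lies in one copy of $P$, and the case $h=0$ is symmetric. If $h=v=2$, the two walks go back and forth along single edges $e$ and $f$. The four vertices of the cycle then lie in $e\times f$, so the cycle is this square.
\end{proof}

In particular, $\Pi_p\cart\Pi_p$ is a template with one color, $4p^4$ vertices, degree $2p$, and $p^6$ squares, and it has no other $4$-cycles.

\subsection{Packing many products on one vertex set}

\begin{lemma}[Dense template]\label{lem:dense}
For every odd prime $p$ and every integer $1\le t\le p$, one can construct in $O(tp^5)$ time a bipartite $(\Pi_p,\Pi_p)$-template with $t$ colors, $4p^4$ vertices, maximum degree at most $tp$, and $tp^{6-o(1)}$ squares, in which every $4$-cycle is a square.
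\end{lemma}
\begin{proof}
Let $\xi$ be a non-square in $\F_p$, let $\F=\F_p(\sqrt\xi)$, and put $\omega=1+\sqrt\xi$. Neither $\omega$ nor $\omega^2=1+\xi+2\sqrt\xi$ lies in $\F_p$. Every $z\in\F$ has a unique representation
\[
 z=\phi(z)+\psi(z)\,\omega,\qquad \phi(z),\psi(z)\in\F_p,
\]
and the maps $\phi$ and $\psi$ are $\F_p$-linear. Choose a set $\Lambda\subseteq\F_p$ of $t$ colors and a set $I\subseteq\F_p$ of size $(p-1)/2$. Define
\[
 Z=\{z:\psi(z)\in\Lambda,\ \phi(z)-\psi(z)\in I\},\qquad
 W=\{w:\phi(w)\in\Lambda,\ \phi(w)-\psi(w)\notin I\}.
\]
These sets are disjoint. The \emph{color} of $z\in Z$ is $\psi(z)$, and the color of $w\in W$ is $\phi(w)$. Each color has $(p-1)/2$ elements in $Z$ and $(p+1)/2$ elements in $W$.

Let $H_0$ be the graph on $\F^2\times\{0,1\}^2$ with the following edges, for all $v\in\F^2$ and $i,j\in\{0,1\}$:
\begin{align*}
 \text{horizontal edges}\quad &\{(v,0,j),\ (v+\gamma(z),1,j)\} &&(z\in Z),\\
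 \text{vertical edges}\quad &\{(v,i,0),\ (v+\gamma(w),i,1)\} &&(w\in W).
\end{align*}
We call the first listed endpoint the \emph{tail} of the edge, and we call $z$ or $w$ its \emph{parameter}. An edge has the color of its parameter. The graph has $4p^4$ vertices, is $tp$-regular, and is bipartite according to the parity of $i+j$. Each vertex is incident to exactly one edge with each parameter in $Z\cup W$.

\paragraph{Every $4$-cycle of $H_0$ is a parallelogram.}
Traverse a $4$-cycle, and call an edge \emph{rising} if it is traversed away from its tail and \emph{falling} otherwise. A rising edge with parameter $s$ adds $\gamma(s)$ to $v$ and adds $1$ to $i+j$. A falling edge subtracts the same amounts. Hence there are two rising edges and two falling edges, and by~\eqref{eq:sidon} they can be matched into two pairs, each consisting of a rising edge and a falling edge with the same parameter.

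Two distinct edges with the same parameter share no vertex, so the edges of each pair are opposite on the cycle. If all four edges were horizontal, or all four were vertical, then rising and falling edges would alternate, and opposite edges would both rise or both fall. Thus one pair has a parameter $z\in Z$ and the other has a parameter $w\in W$. The cycle is therefore
\[
 R(v,z,w):\quad (v,0,0),\ \ (v+\gamma(z),1,0),\ \ (v+\gamma(z)+\gamma(w),1,1),\ \ (v+\gamma(w),0,1)
\]
for some $v\in\F^2$. Conversely, distinct choices of $(v,z,w)$ give distinct $4$-cycles.

\paragraph{Removing the parallelograms with two colors.}
For $v=(x,y)\in\F^2$, put $\rho(v)=\phi(x)$. Let $S$ be the set of Lemma~\ref{lem:behrend}. The template $H$ is the spanning subgraph of $H_0$ that keeps an edge of color $\lambda$ according to the following rule.
\begin{center}
\begin{tabular}{lll}
Edge & Tail & Kept when\\
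\hline
horizontal & $(v,0,0)$ & $\rho(v)+2\lambda\in S$\\
vertical & $(v,0,0)$ & $\rho(v)+2\lambda\in S$\\
horizontal & $(v,0,1)$ & $\rho(v)+\lambda\in S$\\
vertical & $(v,1,0)$ & always
\end{tabular}
\end{center}
Consider $R(v,z,w)$, and let $\lambda=\psi(z)$ and $\lambda'=\phi(w)$ be its colors. Since $\rho(v+\gamma(w))=\rho(v)+\lambda'$, this cycle is in $H$ if and only if the three values
\[
 \rho(v)+2\lambda,\qquad \rho(v)+2\lambda',\qquad \rho(v)+\lambda'+\lambda
\]
belong to $S$. The third value is the average of the first two. By Lemma~\ref{lem:behrend}, the cycle is in $H$ if and only if $\lambda=\lambda'$ and $\rho(v)+2\lambda\in S$.

Thus every $4$-cycle of $H$ is monochromatic. Each value of $\rho$ is attained by $p^3$ vectors, so the number of $4$-cycles of $H$ is
\[
 t\cdot\frac{p-1}{2}\cdot\frac{p+1}{2}\cdot|S|\,p^3=tp^{6-o(1)}.
\]

\paragraph{Embedding a color class.}
Fix $\lambda\in\Lambda$, and consider the following vectors of $\F^2$:
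\[
 e_1=(1,2\lambda\omega),\qquad e_2=(0,1),\qquad e_3=(\omega,2\lambda\omega),\qquad e_4=(0,\omega^2).
\]
They form a basis over $\F_p$. Indeed, suppose that $\sum_r c_re_r=0$ with all $c_r\in\F_p$. The first coordinate gives $c_1=c_3=0$, because $\omega\notin\F_p$. The second then gives $c_2=c_4=0$, because $\omega^2\notin\F_p$.

The parameters of color $\lambda$ have the form $z=u+\lambda\omega$ or $w=\lambda+u\omega$, with $u\in\F_p$. Expanding the squares gives
\begin{equation}\label{eq:expand}
 \gamma(u+\lambda\omega)=\gamma(\lambda\omega)+ue_1+u^2e_2,
 \qquad
 \gamma(\lambda+u\omega)=\gamma(\lambda)+ue_3+u^2e_4.
\end{equation}
For a vertex $(v,i,j)$, write $v-i\gamma(\lambda\omega)-j\gamma(\lambda)=\sum_r c_re_r$, and set
\[
 \iota_\lambda(v,i,j)=\Bigl(\bigl((c_1,c_2),i\bigr),\ \bigl((c_3,c_4),j\bigr)\Bigr).
\]
This is a bijection onto $V(\Pi_p\cart\Pi_p)$. By~\eqref{eq:expand}, following a horizontal edge of color $\lambda$ from its tail adds $(u,u^2)$ to $(c_1,c_2)$, changes $i$ from $0$ to $1$, and changes nothing else. Its image is therefore a horizontal edge of $\Pi_p\cart\Pi_p$. In the same way, a vertical edge of color $\lambda$ is mapped to a vertical edge.

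Every $4$-cycle of $H$ is monochromatic and has two edges of each kind, so it is a square by Lemma~\ref{lem:product}. Finally, once $S$ is stored in a table and one $4\times4$ matrix is inverted for each color, each edge of $H_0$ and its image are computed in constant time.
\end{proof}

\subsection{Completing the reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both cases below we choose a prime $p\in[N^\theta/2,N^\theta]$ for some $\theta\le2/3$. Then $\Pi_p$ has degree at most $N$ and at most $N^2$ edges, so Lemma~\ref{lem:label} applies to $(\Pi_p,\Pi_p)$-templates.

Suppose first that $\delta\le1/4$, so that $\kappa=1+2\delta$. Take $\theta=4\delta/\kappa$, and let $H$ consist of $\lceil N^4/p^6\rceil$ vertex-disjoint copies of $\Pi_p\cart\Pi_p$, each with its own color. It has $n=\Theta(N^4/p^2)=\Theta(N^{4/\kappa})$ vertices, degree $2p=O(n^\delta)$, and at least $N^4$ squares.

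Suppose next that $\delta>1/4$, so that $\kappa=\delta+5/4$. Take $\theta=1/\kappa$, and let $H$ be the template of Lemma~\ref{lem:dense} with $t=\lceil p^{4\delta-1}\rceil\le p$. It has $n=4p^4=\Theta(N^{4/\kappa})$ vertices, maximum degree $O(p^{4\delta})=O(n^\delta)$, and $p^{4\delta+5-o(1)}=N^{4-o(1)}$ squares.

In either case, adding $O(n)$ isolated vertices makes the maximum degree at most $n^\delta$. The graph $H$ is bipartite and all its $4$-cycles are squares. Draw $N^{o(1)}$ samples according to Lemma~\ref{lem:label}. If there is no hyperclique, then no sample has a $4$-cycle. Otherwise, some sample has one with high probability. The template and each sample take $O(n^{1+\delta})$ time. Reading the input takes $O(N^3)$ time, which is smaller, since $4(1+\delta)/\kappa\ge10/3$.
\end{proof}

\subsection{Smaller stretch}

When the edges have lengths, one factor may be complete bipartite, provided that its edges are long enough for its $4$-cycles to be longer than the squares.

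\begin{proof}[Proof of Theorem~\ref{thm:small}]
For the first part, let $P=K_{N,N}$, and let $Q$ be the graph of Lemma~\ref{lem:wenger} for a prime $p\in[N^{\eps/3}/2,N^{\eps/3}]$. Both satisfy the assumptions of Lemma~\ref{lem:label}. The template $P\cart Q$ has $4Np^3$ vertices, $O(N^2p^3)$ edges, and $N^2p^4$ squares.

Give the horizontal edges length $2$ and the vertical edges length $1$. A square has length $6$. By Lemma~\ref{lem:product}, any other cycle has at least four horizontal edges, or at least eight vertical edges, or two horizontal edges and at least four vertical edges. Its length is thus at least $8$, and an algorithm with stretch below $4/3$ decides whether a sample contains a square. Testing $O(N^2/p^4)$ samples takes time
\[
 \Ot\!\left(\frac{N^2}{p^4}\bigl(N^2p^3+N^{2-\eps}p^6\bigr)\right)
 =\Ot\!\left(\frac{N^4}{p}+N^{4-\eps}p^2\right)=\Ot(N^{4-\eps/3}).
\]

For the second part, let $P=K_{p,p}$ and $Q=\Pi_p$ for a prime $p\in[N^{2/3}/2,N^{2/3}]$. The template $P\cart Q$ has $4p^4$ edges and $p^5$ squares. In each sample, replace every horizontal edge by a path with three edges and every vertical edge by a path with two edges. A square becomes a cycle of length $10$. By Lemma~\ref{lem:product}, every other cycle has length at least $\min\{4\cdot3,\ 6\cdot2,\ 2\cdot3+4\cdot2\}=12$. Hence stretch below $6/5$ detects a square. We need $O(N^4/p^5)=O(N^{2/3})$ samples, each with $O(N^{8/3})$ edges, so the total time is $\Ot(N^{(8\beta+2)/3})$.
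\end{proof}

\subsection{The limit of the method}

We use the standard bound that a graph with $r$ vertices and no $4$-cycle has at most $r^{3/2}$ edges~\cite{KST}.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The \emph{type} of an edge is the part that its triple misses. By soundness, the edges of one type contain no $4$-cycle, so $m\le4n^{3/2}$. It is therefore enough to prove the bound $O(m^{6/5})$.

Fix one $4$-cycle for each quadruple that is carried. Up to rotation and reflection, there are three cyclic orders of the four types. After renaming the parts, at least a third of the fixed cycles have the order $A,B,C,D$. Give every vertex a random position in $\{0,1,2,3\}$. Keep such a cycle if its edges of types $A,B,C,D$ join the positions $\{0,1\},\{1,2\},\{2,3\},\{3,0\}$, respectively. Each is kept with probability $4^{-4}$, so for some choice of positions the set $\mathcal Q$ of kept quadruples contains a constant fraction of all carried quadruples.

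For $(b,d)\in B\times D$, define a bipartite graph $F_{b,d}$. Its nodes are the edges of types $A$ and $C$ whose triples contain $b$ and $d$. Each quadruple of $\mathcal Q$ that contains $b$ and $d$ links the edge of type $A$ on its cycle to the edge of type $C$. These two edges determine the quadruple, so $F_{b,d}$ is simple.

We claim that $F_{b,d}$ has no $4$-cycle. Otherwise there are distinct quadruples $q_1,\dots,q_4$ such that $q_1,q_2$ share their edge of type $A$, as do $q_3,q_4$, and $q_2,q_3$ share their edge of type $C$, as do $q_4,q_1$. Sharing the edge of type $A$ implies sharing the vertex at position $1$, and sharing the edge of type $C$ implies sharing the vertex at position $2$. The four edges of type $B$ thus have the form $x_1y_1$, $x_1y_2$, $x_2y_2$, $x_2y_1$. They are distinct, since each of them, together with $b$, determines its quadruple. They form a $4$-cycle with edges of a single type, which contradicts soundness.

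Let $k_{b,d}$ be the number of quadruples of $\mathcal Q$ that contain $b$ and $d$. By the claim, $F_{b,d}$ has at least $k_{b,d}^{2/3}$ nodes. Different pairs $(b,d)$ have disjoint sets of nodes, and the same argument applies to the pairs $(a,c)\in A\times C$. Hence
\[
 \sum_{b,d}k_{b,d}^{2/3}\le m
 \qquad\text{and}\qquad
 \sum_{a,c}k_{a,c}^{2/3}\le m.
\]
Call a pair \emph{light} if its count is at most $m^{3/5}$, and \emph{heavy} otherwise. A light count $k$ satisfies $k\le m^{1/5}k^{2/3}$, so at most $2m^{6/5}$ quadruples contain a light pair. Each sum has at most $m^{3/5}$ heavy terms, so at most $m^{6/5}$ quadruples consist of two heavy pairs. Therefore $|\mathcal Q|\le3m^{6/5}$.
\end{proof}

\end{document}
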